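\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\Vg}{V_{\mathrm{geo}}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\git}{/\!\!/}

\title{Weyl group representations attached to hyperspherical varieties}
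\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kapon and Shtotland described combinatorially the Weyl group representation on the top Borel--Moore homology of $M\times_{\fg^*}T^*(G/B)$ when $M$ is the cotangent bundle of a smooth spherical variety. We give a combinatorial description for every hyperspherical variety, polarized or not. It holds more generally for all Whittaker inductions of symplectic representations and for the cotangent bundles of all smooth $G$-varieties. We deduce the conjecture of Finkelberg, Ginzburg and Travkin that the zero level of the Borel moment map of a hyperspherical variety is Lagrangian. We also prove their duality conjecture for Weyl group representations for all the pairs in their table, with a necessary extra sign in the anomalous cases, and for four further pairs.
\end{abstract}

\section{Introduction}

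Let $G$ be a connected complex reductive group of rank $r$, with maximal torus and Borel subgroup $T\subset B$, roots $\Phi$ and Weyl group $W$. Put $N=|\Phi^+|$ and $\fn=[\mathfrak b,\mathfrak b]$. Identify $\fg^*$ with $\fg$ by an invariant form that is rational and positive definite on cocharacters. Let $M$ be a smooth connected Hamiltonian $G$-variety with moment map $\mu:M\to\fg$, and write $\mu_y=(\mu,y)$.

For $\xi\in\ft$ let $G_\xi$ be its centralizer, with Weyl group $W_\xi$, with $N_\xi$ positive roots, and with Springer resolution $\widetilde\cN_\xi\to\cN_\xi$. Put
\[
\Lambda_\xi=\mu^{-1}(\xi+\fn),\qquad
\tL_\xi=\mu^{-1}(\xi+\cN_\xi)\times_{\cN_\xi}\widetilde\cN_\xi .
\]
If $Z=\mu^{-1}(\xi+\fn\cap\fg_\xi)$ and $B_\xi=B\cap G_\xi$, then $\Lambda_\xi=B\times^{B_\xi}Z$ and $\tL_\xi=G_\xi\times^{B_\xi}Z$. So the irreducible components of the two varieties correspond, and
\begin{equation}\label{eq:dim}
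\dim\tL_\xi=\dim\Lambda_\xi-N+2N_\xi .
\end{equation}
The group $W_\xi$ acts on the Springer sheaf, and hence on
\[
\Vg(M,\xi)=H^{BM}_{2\dim\tL_\xi}(\tL_\xi,\C).
\]
This is the convolution action \cite[\S8.6]{CG}. It has two normalizations, which differ by $\sgn$. As in \cite{KS}, we use the one in which $M=\mathrm{pt}$ gives the trivial representation. Put $\Vg(M)=\Vg(M,0)$.

\subsection*{Known results}

Let $M$ be hyperspherical in the sense of \cite[\S3.5]{BZSV}. Finkelberg, Ginzburg and Travkin conjectured the following.
\begin{itemize}
\item[(L)] $\Lambda_0$ is Lagrangian \cite[Conjecture 1.1.1(a)]{FGT}.
\item[(D)] If $M^\vee$ is the dual of $M$, then $\Vg(M^\vee)\cong\sgn\otimes\Vg(M)$. This is \cite[Conjecture 1.1.2]{FGT}, with the sign corrected as in \cite{Sht} and \cite[Conjecture 1.6.1]{BFT}.
\end{itemize}

The best general description of $\Vg$ is the main theorem of Kapon and Shtotland \cite{KS}. For a smooth spherical variety $X$, it identifies $\Vg(T^*X)$ with a module $V_{\mathrm{comb}}(X)$ built from Knop's action \cite{Kn} on the Borel orbits. Ma, Qiu, Yun and Zou \cite{MQYZ} treat $T^*X$ under a connectedness hypothesis. They also treat the theta correspondence for even orthogonal and symplectic groups.

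Statement (L) is known for twisted cotangent bundles of spherical varieties. For the pairs attached to basic classical Lie superalgebras, (L) and the equality of dimensions in (D) were checked case by case in \cite{FGT,Ko}. The paper \cite{FGT} asks for the representations in these cases. Statement (D) is proved in \cite{Sht} for one family and in \cite{KS} for two more. In \cite{BFT} it is deduced, in a number of polarized cases, from the local conjecture of \cite{BZSV}.

\subsection*{New results}

\begin{defn}\label{def:quad}
We call $M$ \emph{quadratic} if there are $G$-maps $M\to\cE\to X$, with $X$ smooth, and the following hold.
\begin{itemize}
\item[(Q0)] $M$ has a $\mathbb G_m$-action that commutes with $G$ and scales $\mu$ with nonzero weight.
\item[(Q1)] $\cE\to X$ is an equivariant torsor under an equivariant symplectic vector bundle $(E,\omega)$, and $M\to\cE$ is an equivariant torsor under the pullback of $T^*X$.
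\item[(Q2)] $\mu_y(m+\lambda)=\mu_y(m)+\lambda(y\cdot z)$ for $y\in\fg$, $m$ over $z\in X$, and $\lambda\in T_z^*X$.
\item[(Q3)] If $y\cdot z=0$, the function induced by $\mu_y$ on the affine space $\cE_z$ has degree at most $2$, with quadratic part $\frac12\omega(yv,v)$.
\end{itemize}
\end{defn}

The cotangent bundle of any smooth connected $G$-variety $X$ is quadratic, with $\cE=X$. Next, let a closed subgroup $K\subset G$ act on a symplectic vector space $E_0$ by affine transformations, with moment map $\nu$. The Hamiltonian induction
\[
G\times^K\{(v,\eta)\in E_0\times\fg^*:\ \eta|_{\mathfrak k}=\nu(v)\}
\]
satisfies (Q1)--(Q3) with $X=G/K$ and $\cE=G\times^KE_0$. Whittaker inductions of symplectic representations are by definition of this form, and they are graded \cite[\S3.4]{BZSV}. Every hyperspherical variety is such a Whittaker induction \cite[Theorem 3.6.1]{BZSV}. So \emph{every hyperspherical variety is quadratic}.

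In this generality there is no finite set of Borel orbits to work with, and we use the following substitute. For a subtorus $S\subset T$ let $L_S=Z_G(S)$, with roots $\Phi_S$. Put $N_S=|\Phi_S^+|$ and $d_S=\dim T/S$. For a self-dual representation of $S$, the \emph{half product} is the product of its nonzero weights, one from each opposite pair, counted with multiplicity. It is a polynomial on $\fs$, defined up to sign. We view it on $\ft$ by orthogonal projection.

\begin{defn}
A \emph{branch} of $M$ with torus $S$ is a connected component $C$ of
\[
\{m\in M:\ \Stab_T(m)^\circ=S,\ \ \mu(m)\in\ft,\ \ \alpha(\mu(m))\ne0\text{ for all }\alpha\in\Phi_S\}.
\]
Let $P_C$ be the half product of the $S$-module $T_mM$, for $m\in C$. Put
\[
c(C)=\tfrac12\dim C-d_S,\qquad \delta_C=P_C\prod_{\alpha\in\Phi_S^+}\alpha\ \in\C[\ft].
\]
\end{defn}

There are finitely many branches. The group $W$ permutes them, and $w\delta_C=\pm\delta_{wC}$. So the external direct sum $\bigoplus_C\C\delta_C$ is a signed permutation representation of $W$.

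\begin{mainthm}\label{A}
Let $M$ be quadratic and $\xi\in\ft$. Let $\Sigma_\xi$ be the set of branches whose torus $S$ satisfies $\xi\perp\fs$. Then $\Lambda_\xi$ is empty if and only if $\Sigma_\xi$ is empty. Otherwise, with $c_\xi=\max_{C\in\Sigma_\xi}c(C)$, we have $\dim\Lambda_\xi=\frac12\dim M+c_\xi$ and
\[
\Vg(M,\xi)\ \cong\bigoplus_{C\in\Sigma_\xi,\ c(C)=c_\xi}\C\,\delta_C
\qquad\text{as $W_\xi$-modules.}
\]
\end{mainthm}

\begin{mainthm}\label{B}
Let $M$ be hyperspherical or, more generally, quadratic and affine with $\C[M]^G$ Poisson commutative. Then $c(C)=0$ for every branch, and every nonempty $\Lambda_\xi$ is Lagrangian. In particular {\rm(L)} holds. Moreover $\Vg(M)\cong\bigoplus_C\C\delta_C$, summed over all branches.
\end{mainthm}

If $X$ is smooth and spherical, then $\Lambda_0\subset T^*X$ is a finite union of conormal bundles, so $c_0=0$. Theorem~\ref{A} then expresses the module of \cite{KS} as $\bigoplus_C\C\delta_C$. Thus Theorem~\ref{A} removes three restrictions from the setting of \cite{KS}: that $M$ is a cotangent bundle, that the action is spherical, and that $\xi=0$.

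The factor $P_C$ accounts for signs that do not occur for cotangent bundles. For $T^*X$ it is the determinant of $\fs$ on the normal space of $X^S$, which is invariant under the stabilizer of $C$. For $Sp_{2n}$ acting on $\C^{2n}$, the only branch is the origin and $\delta_C=P_C=x_1\cdots x_n$.

Theorem~\ref{B} reduces (D) to a comparison of branches. We carry this out for the following pairs, where $m,n\ge1$. The varieties $M$ are recalled in Section~\ref{s:dual}.

\begin{center}
\begin{tabular}{c|c|c|c|c}
&name&$G$&$G^\vee$&$M^\vee$\\\hline
1&$\mathfrak{gl}(m|n)$&$GL_m\times GL_n$&$GL_m\times GL_n$&$T^*\mathrm{Hom}(\C^m,\C^n)$\\
2&$\mathfrak{osp}(2m|2n)$&$SO_{2m}\times SO_{2n+1}$&$SO_{2m}\times Sp_{2n}$&$\C^{2m}\otimes\C^{2n}$\\
3&$\mathfrak{osp}(2m+1|2n)$&$Sp_{2m}\times Sp_{2n}$&$SO_{2m+1}\times Sp_{2n}$&$\C^{2m+1}\otimes\C^{2n}$\\
4&$\mathfrak f(4)$&$PSp_6\times PGL_2$&$Spin_7\times SL_2$&$\C^8\otimes\C^2$\\
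5&$\mathfrak g(3)$&$G_2\times SL_2$&$G_2\times SL_2$&$\C^7\otimes\C^2$\\
6&Ginzburg--Rallis&$PGL_6$&$SL_6$&$\wedge^3\C^6$\\
7&&$PSp_{10}$&$Spin_{11}$&$\C^{32}$\\
8&&$PSO_{12}$&$Spin_{12}$&$\C^{32}$\\
9&&$E_7^{\rm ad}$&$E_7^{\rm sc}$&$\C^{56}$
\end{tabular}
\end{center}

Rows 1--5 are the whole of \cite[Table 1]{FGT}, and rows 6--9 come from \cite{MWZ}. Rows 3 and 5 are anomalous, and there $G^\vee$ is a metaplectic dual group.

\begin{mainthm}\label{C}
For each pair in the table, let $\rho$ be the character by which $W$ acts on the half product of $M^\vee$. Then
\[
\Vg(M)\cong\sgn\otimes A,\qquad \Vg(M^\vee)\cong\rho\otimes A,
\]
where $A$ is the explicit module \eqref{eq:A}. In all rows other than 3 and 5 we have $\rho=1$, so {\rm(D)} holds. In rows 3 and 5, {\rm(D)} holds after a twist by $\rho$ and fails without it.
\end{mainthm}

Row 1 with $m=n$ is in \cite{KS}, and some other polarized cases are accessible through \cite{BFT}. Our proof does not use the local conjecture. We do not prove (D) for arbitrary dual pairs.

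The proof of Theorem~\ref{A} counts points over finite fields, using an exact stationary phase identity in the spirit of Duistermaat and Heckman. The use of subtori to describe Knop's action is due to Ressayre \cite{Res}. Extracting integers from leading terms of sums of Green functions is a method of Reeder \cite{Ree}, developed for periods of Deligne--Lusztig characters in \cite{LMS,Shi}.

\section{Fixed loci}\label{s:fix}

Let $M$ be quadratic, let $S\subset T$ be a subtorus, and let $Y$ be a connected component of $M^S$. Then $Y$ is a smooth Hamiltonian $L_S$-variety with moment map $\mu|_Y$. For $x\in\fs$ the function $\mu_x$ is constant on $Y$. The $\mathbb G_m$-action in (Q0) preserves $Y$, so the constant is zero:
\begin{equation}\label{eq:perp}
\mu(M^S)\perp\fs .
\end{equation}
A torus acting on an affine space by affine maps fixes a nonempty affine subspace. So $M^S\to\cE^S\to X^S$ are torsors under $T^*X^S$ and $E^S$ respectively. Hence the components of $M^S$ and $X^S$ correspond, and $Y$ is a quadratic $L_S$-variety. Its branches are the branches of $M$ contained in $Y$. A branch with torus $S$ contained in $Y$ is said to have \emph{type} $(S,Y)$.

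By Sumihiro's theorem, $M$ and $X$ are covered by finitely many $T$-stable affine open sets. Embed each of them as a closed subvariety of a $T$-module. Let $\Omega$ be a finite $W$-stable set of characters containing $\Phi$ and the weights of these modules. A \emph{flat} is the identity component of the common kernel of a subset of $\Omega$. Every $\Stab_T(m)^\circ$ is a flat, so there are finitely many branches.

For a flat $S$, let $U_S\subset\fs^\perp$ be the complement of the root hyperplanes of $L_S$ and of the subspaces $\fs'^\perp$ for all flats $S'\supsetneq S$. It is dense and open. Here orthogonal complements are taken in $\ft$.

\begin{lemma}\label{l:branch}
Let $Y^\sharp$ be the set of $m\in Y$ such that $\mu(m)$ lies in $\ft$ and is regular in $\fl_S$.
\begin{enumerate}
\item $Y^\sharp$ is empty, or smooth and symplectic of pure dimension $\dim Y-2N_S$.
\item The branches of type $(S,Y)$ are open in $Y^\sharp$ and are permuted transitively by the Weyl group of $L_S$. Each is smooth over $\fs^\perp$ and satisfies
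\[
c(C)=\tfrac12\dim Y-N_S-d_S\ge0 .
\]
\item If $S$ is a flat, then $Y\cap\mu^{-1}(U_S)$ is a dense open subset of the union of the branches of type $(S,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L_S$. The preimage in $Y$ of the regular semisimple set of $\fl$ is $L\times^{\mathrm{Norm}_L(T)}Y^\sharp$. This gives smoothness and the dimension. Since $Y$ is irreducible, it also shows that the Weyl group of $L$ is transitive on the components of $Y^\sharp$.

The space $T_mY^\sharp$ is the symplectic orthogonal in $T_mY$ of $\sum_{\alpha\in\Phi_S}\fg_\alpha\cdot m$. On the latter space the symplectic form is the Kirillov--Kostant form at $\mu(m)$, which is nondegenerate. This proves (1).

The map $\mu|_{Y^\sharp}$ is a moment map for $T$. So the image of its differential at $m$ is the orthogonal of $\operatorname{Lie}\Stab_T(m)$. Thus $\Stab_T(m)^\circ=S$ exactly on the open set where $Y^\sharp\to\fs^\perp$ is smooth. The $T$-orbits in this set are isotropic of dimension $d_S$, so $c(C)\ge0$. This proves (2).

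If $m\in Y$ and $\mu(m)\in U_S$, then \eqref{eq:perp} forces the flat $\Stab_T(m)^\circ$ to equal $S$. Density follows from (2).
\end{proof}

A \emph{pair} is $\pi=(S,Y)$, with $S$ a flat and $Y$ a component of $M^S$. Write $(S,Y)\le(S',Y')$ if $S\subset S'$ and $Y\supset Y'$. This is a finite poset with an action of $W$. Its least element is $\pi_0=(S_0,M)$, where $S_0$ is the smallest flat, and $L_{S_0}=G$.

Define $P_\pi$ and $\delta_\pi$ by the same formulas as for branches, using any $m\in Y$. If $w\pi=\pi$, define signs by
\[
wP_\pi=\eta_\pi(w)P_\pi,\qquad w\delta_\pi=\chi_\pi(w)\delta_\pi .
\]
Note that $\chi_{\pi_0}=\sgn$.

\section{Proof of Theorem \ref{A}}

\subsection{Reduction to finite fields}

Fix $\xi\in\ft$ and $w\in W_\xi$, with a representative $\dot w\in G_\xi$. Spread out all the data above over a finitely generated subring of $\C$, with $G$ split. The data include $\xi$, the pairs, the branches and the components of $\tL_\xi$. Specialize at a sufficiently general closed point, of large characteristic.

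Then (Q1)--(Q3) and the statements of Section~\ref{s:fix} about flats remain true. Linear relations and orthogonality relations among $\Omega$, the flats and $\xi$ are unchanged. By generic base change, so is the $W_\xi$-module $H_c^*(\tL_\xi)$, now taken with coefficients in $\overline{\mathbb Q}_\ell\cong\C$.

Let $q$ run through large powers of the order of the residue field, and let $F_0$ be the split Frobenius over $\Fq$. Put $F=\dot wF_0$ on $M,\cE,X$, and $F=\mathrm{Ad}(\dot w)F_0$ on $G$ and $\fg$. By Lang's theorem $F$ is conjugate to $F_0$ by an element of $G_\xi$. So it defines an $\Fq$-structure on all these objects. It preserves $T$ and acts on pairs and branches as $w$.

\emph{In this section all pairs are $F$-stable.} We abbreviate $\eta_\pi(w)$ and $\chi_\pi(w)$ to $\eta_\pi$ and $\chi_\pi$.

Fix a nontrivial additive character $\psi$ of $\Fq$. For a function $f$ on $\fl^F$ or on $\ft^F$, put $\hat f(y)=\sum_{y'}\psi((y,y'))f(y')$. Let $L\supset T$ be an $F$-stable Levi subgroup with $N_L$ positive roots, and put $\epsilon_L=(-1)^{\Fq\text{-rank of }L}$. Let $Q^L_T$ be its Green function, viewed on nilpotent elements. For an $L^F$-invariant function $f$ on $\fl^F$, put
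\[
(\res_Lf)(x)=\frac{|T^F|}{|L_x^F|}\sum_{n\in\fl_x^F\text{ nilpotent}}Q_T^{L_x}(n)\,f(x+n),\qquad x\in\ft^F,
\]
where $L_x$ is the centralizer of $x$. This is the transpose of Deligne--Lusztig induction $R_\ft^\fl$ for the pairings $|L^F|^{-1}\sum fg$ and $|T^F|^{-1}\sum fg$.

We use two known facts, valid when the characteristic and $q$ are large.
\begin{itemize}
\item[(F1)] $\widehat{R^\fl_\ft\phi}=\epsilon_L\epsilon_Tq^{N_L}R^\fl_\ft\hat\phi$. See \cite[Corollary 6.2.17]{Le}; the case of a torus goes back to \cite{Sp,Ka}. By transposition,
\[
\res_L\hat f=\epsilon_L\epsilon_T\,q^{N_L}\,\widehat{\res_Lf}.
\]
\item[(F2)] If $L$ is split and $T$ has type $w$, then $Q^L_T(n)$ is the alternating trace of Frobenius composed with $w$ on the cohomology of the Springer fibre of $n$ \cite{Sp,Ka,Lus}. Here the Springer action is trivial on $H^0$, so it differs from our normalization by $\sgn$.
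\end{itemize}

For a pair $\pi=(S,Y)$ and $L=L_S$, define functions on $\fl^F$ and $\ft^F$ by
\[
f_\pi(y)=q^{-\dim Y/2}\,\#\{m\in Y^F:\mu(m)=y\},\qquad a_\pi=q^{N_S}\res_Lf_\pi .
\]
Write $w=w_1w_2$, with $w_1$ in the Weyl group of $L$ and $w_2\Phi_S^+=\Phi_S^+$. Then $\epsilon_L\epsilon_T=\det w_1$, which is the sign by which $w$ acts on $\prod_{\alpha\in\Phi_S^+}\alpha$. Thus $\chi_\pi=\epsilon_L\epsilon_T\eta_\pi$, and (F1) gives
\begin{equation}\label{eq:F}
\chi_\pi\,\hat a_\pi=\eta_\pi\res_L\hat f_\pi .
\end{equation}

\subsection{Stationary phase}

For $x\in\ft^F$, let $S[x]$ be the flat cut out by those $\beta\in\Omega$ that are trivial on $S$ and vanish at $x$. It is the smallest flat that contains $S$ and whose Lie algebra contains $x$. It is $F$-stable, and $L_x=L_{S[x]}$. By the choice of $\Omega$, the zero set of the vector field $x$ on $X^S$ is $X^{S[x]}$.

\begin{lemma}\label{l:phase}
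For $x\in\ft^F$ and nilpotent $n\in\fl_x^F$,
\[
\eta_\pi\,\hat f_\pi(x+n)=\sum_{\pi'=(S[x],Y')\ge\pi}\eta_{\pi'}\,\hat f_{\pi'}(n).
\]
\end{lemma}

\begin{proof}
Let $X_Y$ be the component of $X^S$ under $Y$. For $z\in X_Y$ we have $\dim Y=2\dim X_Y+\dim E_z^S$. Sum first along the fibres of $Y\to\cE^S$. By (Q2), for $y\in\fl^F$,
\begin{equation}\label{eq:fibre}
\hat f_\pi(y)=\sum_{z\in X_Y^F,\ y\cdot z=0}\ q^{-\dim E_z^S/2}\sum_{v\in(\cE_z^S)^F}\psi(\mu_y(v)).
\end{equation}
Take $y=x+n$ and $S'=S[x]$. Isotropy algebras are closed under Jordan decomposition. So $y\cdot z=0$ if and only if $z\in X^{S'}$ and $n\cdot z=0$. Such a point $z$ lies under a unique component $Y'\subset Y$ of $M^{S'}$, and $\pi'=(S',Y')$ is $F$-stable.

Let $E'$ be the sum of the nonzero $S'$-weight spaces of $E_z^S$, and let $\dim E'=2k$. Each point of $\cE_z^S$ is uniquely $v_0+v$ with $v_0\in\cE_z^{S'}$ and $v\in E'$. The function $\mu_y$ is $S'$-invariant, so it has no term linear in $v$. Also $\mu_x(v_0)=0$ by \eqref{eq:perp}. Thus (Q3) gives
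\[
\mu_y(v_0+v)=\mu_n(v_0)+\tfrac12\omega(yv,v).
\]
Comparing \eqref{eq:fibre} for $\pi$ and for $\pi'$, we see that it suffices to prove
\begin{equation}\label{eq:gauss}
\sum_{v\in E'^F}\psi\bigl(\tfrac12\omega(yv,v)\bigr)=\eta_\pi\eta_{\pi'}\,q^k .
\end{equation}

Let $P$ be the half product for $S'$ on the normal space of $Y'$ in $Y$. The weights of that space are restrictions of elements of $\Omega$ that are trivial on $S$ but not on $S'$. Hence $P(x)\ne0$.

These weights are also those of $E'\oplus\nu\oplus\nu^*$, where $\nu$ is the normal space of $X^{S'}$ in $X^S$ at $z$. Since $n$ is nilpotent and commutes with $x$, we get
\[
P(x)^2=(-1)^k\det(y|E')\cdot\det(x|\nu)^2,\qquad \det(x|\nu)\in\Fq^\times .
\]
So the quadratic form in \eqref{eq:gauss} is nondegenerate. The determinant of $\omega$ is a square, so the signed discriminant of the form is $P(x)^2$ modulo squares in $\Fq^\times$. The Gauss sum of a nondegenerate form in $2k$ variables is $q^k$ if its signed discriminant is a square, and $-q^k$ otherwise. Thus the sum in \eqref{eq:gauss} is $q^k$ times the sign $P(x)^q/P(x)$.

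Since $F_0x=w^{-1}x$, we have $P(x)^q=(wP)(x)$. Finally, $P_{\pi'}/P$ is the half product for $S'$ on the normal space of $Y$ in $M$. Its restriction to $\fs$ is $\pm P_\pi\neq0$, so $w$ acts on it by $\eta_\pi$. Therefore $wP=\eta_\pi\eta_{\pi'}P$, which proves \eqref{eq:gauss}.
\end{proof}

\subsection{An exact formula}

\begin{prop}\label{p:exact}
For every pair $\pi=(S,Y)$, the number
\[
u_\pi=q^{N_S-\dim Y/2}\,\#\{m\in Y^F:\mu(m)=\zeta\}
\]
is independent of $\zeta\in U_S^F$. As functions on $\ft^F$,
\[
\sgn(w)\,a_{\pi_0}=\sum_{\pi=(S,Y)}\chi_\pi\,u_\pi\,\mathbf 1_{\fs^\perp}.
\]
\end{prop}

\begin{proof}
Put $b_\pi=\chi_\pi\hat a_\pi$. Multiply the identity of Lemma~\ref{l:phase} by $|T^F|\,|L_x^F|^{-1}Q_T^{L_x}(n)$ and sum over $n$. By \eqref{eq:F}, applied to $\pi$ and to each $\pi'$,
\[
b_\pi(x)=\sum_{\pi'=(S[x],Y')\ge\pi}b_{\pi'}(0).
\]
Define numbers $t_\pi$ by descending induction, so that $b_\pi(0)=\sum_{\pi''\ge\pi}t_{\pi''}$ for all $\pi$.

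A pair $\pi''=(S'',Y'')\ge\pi$ lies above one of the pairs $\pi'$ in the displayed sum if and only if $x\in\fs''$. In that case $\pi'$ is unique. Hence
\[
b_\pi=\sum_{\pi''\ge\pi}t_{\pi''}\mathbf 1_{\fs''}.
\]
The Fourier transform of $\mathbf 1_{\fs^\perp}$ is $q^{d_S}\mathbf 1_\fs$. Therefore
\begin{equation}\label{eq:inv}
\chi_\pi a_\pi=\sum_{\pi''\ge\pi}q^{-d_{S''}}\,t_{\pi''}\,\mathbf 1_{\fs''^\perp}.
\end{equation}
Evaluate at a point $\zeta\in U_S^F$, which exists because $q$ is large. On the right only $\pi''=\pi$ contributes. On the left $L_\zeta=T$, so $a_\pi(\zeta)=q^{N_S}f_\pi(\zeta)=u_\pi$. Thus $\chi_\pi u_\pi=q^{-d_S}t_\pi$, independently of $\zeta$. Substituting this in \eqref{eq:inv} for $\pi_0$ gives the formula.
\end{proof}

\subsection{Leading terms}

Average $u_\pi$ over $\zeta\in U_S^F$ and let $q\to\infty$. Branches are disjoint and irreducible. So Lemma~\ref{l:branch} and the Lang--Weil estimate give
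\[
u_\pi=q^{N_S-\dim Y/2}\,\frac{\#(Y\cap\mu^{-1}(U_S))^F}{\#U_S^F}
=\sum_{C\text{ of type }\pi,\ wC=C}(1+o(1))\,q^{c(C)} .
\]
By Proposition~\ref{p:exact},
\begin{equation}\label{eq:comb}
\sgn(w)\,a_{\pi_0}(\xi)=\sum_{C\in\Sigma_\xi,\ wC=C}\Bigl(\frac{w\delta_C}{\delta_C}+o(1)\Bigr)q^{c(C)} .
\end{equation}

On the other hand, the definition of $a_{\pi_0}$, fact (F2) for $G_\xi$ and the Grothendieck trace formula give
\[
\sgn(w)\,a_{\pi_0}(\xi)=q^{N-\dim M/2}\,\frac{|T^F|}{|G_\xi^F|}\sum_i(-1)^i\tr\bigl(F_0w,H^i_c(\tL_\xi)\bigr).
\]
Here $w$ acts in our normalization. The right side is zero if $\Lambda_\xi$ is empty.

Otherwise let $D=\dim\tL_\xi$. Frobenius acts on $H_c^{2D}$ by $q^D$. By Deligne's theorem its eigenvalues in lower degrees have absolute value at most $q^{D-1/2}$. The operator $w$ has finite order and commutes with $F_0$. The module $H^{2D}_c$ is dual to $\Vg(M,\xi)$, and representations of Weyl groups are self-dual. Since $|T^F|/|G_\xi^F|\sim q^{-2N_\xi}$, equation \eqref{eq:dim} yields
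\begin{equation}\label{eq:geo}
\sgn(w)\,a_{\pi_0}(\xi)=\bigl(\tr(w,\Vg(M,\xi))+o(1)\bigr)\,q^{\dim\Lambda_\xi-\dim M/2}.
\end{equation}

For $w=1$ all leading coefficients in \eqref{eq:comb} and \eqref{eq:geo} are positive. Comparing them proves the assertions about emptiness and dimension. For general $w$, divide both equations by $q^{c_\xi}$ and let $q\to\infty$. The two representations in Theorem~\ref{A} then have the same character. \qed

\section{Proof of Theorem \ref{B}}

Let $C$ be a branch of type $(S,Y)$, and put $L=L_S$. Let $D$ be the component of $Y^\sharp$ in which $C$ is dense. It is a smooth affine symplectic $T$-variety. We show that
\begin{equation}\label{eq:B}
\dim D-d_S=\dim D\git T\le\tfrac12\dim D .
\end{equation}

\emph{The equality.} Choose $m\in D$ with closed $T$-orbit, and put $K=\Stab_T(m)$. The $K$-module $T_mD$ is self-dual, and $K$ acts trivially on $\ft\cdot m$. So the slice representation $T_mD/\ft\cdot m$ is self-dual. Its weights are therefore symmetric under negation, and any vector with all weight components nonzero has a closed $K$-orbit. By Luna's slice theorem \cite{Lu1}, general $T$-orbits in $D$ are closed. They have dimension $d_S$, which gives the equality.

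\emph{The inequality.} By Luna's theorem \cite{Lu2}, the map $M^S\git\mathrm{Norm}_G(S)\to M\git G$ is finite. The group $L$ has finite index in $\mathrm{Norm}_G(S)$, so $Y\git L\to M\git G$ is finite. Also $Y^\sharp\git\mathrm{Norm}_L(T)$ is the open subset of $Y\git L$ on which the discriminant of $\mu$ is nonzero. It follows that $D\git T\to M\git G$ has finite fibres.

Hence there are $\dim D\git T$ functions in $\C[M]^G$ whose restrictions to $D$ are algebraically independent. Their Hamiltonian vector fields are $S$-invariant and annihilate $\mu$, so they are tangent to $D$. They are therefore the Hamiltonian vector fields of the restricted functions. At a general point of $D$ they are linearly independent. They span an isotropic subspace, because $\C[M]^G$ is Poisson commutative. This gives the inequality.

By \eqref{eq:B} we have $c(C)\le0$, so $c(C)=0$ by Lemma~\ref{l:branch}. Theorem~\ref{A} now gives the formula for $\Vg(M)$, and shows that $\dim\Lambda_\xi=\frac12\dim M$ whenever $\Lambda_\xi\neq\emptyset$.

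For a Hamiltonian action of a solvable group, the preimage of a coadjoint orbit is empty or coisotropic \cite[Theorem 1.5.7]{CG}. The variety $\Lambda_\xi$ is the preimage of a one-point coadjoint orbit of $B$. So each of its components is Lagrangian. \qed

\section{Branches in terms of weights}

A Whittaker induction is isomorphic, as a $G$-variety, to $G\times^HV$ for a reductive subgroup $H$ and an $H$-module $V$ \cite[\S3.4]{BZSV}. Let $M=G\times^HV$ satisfy the hypotheses of Theorem~\ref{B}. We may assume that a maximal torus $T_H$ of $H$ lies in $T$. Let $W_H$ be the group of automorphisms of $T_H$ induced by $H$.

For a subtorus $S\subset T_H$, let $Y_S=L_S\times^{H\cap L_S}V^S$ be the component of $M^S$ through the base point. Call $S$ \emph{relevant} if
\begin{equation}\label{eq:rel}
\dim V^S-\dim\fh^S=r-2\dim S .
\end{equation}
This is equivalent to $\frac12\dim Y_S=N_S+d_S$. Let $W(S)$ be the group of all $w\in W$ that preserve $S$ and agree on $S$ with an element of $W_H$.

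\begin{prop}\label{p:weights}
\begin{enumerate}
\item Branches of type $(S,Y_S)$ exist if and only if $S$ is relevant. This gives a bijection between $W$-orbits of branches and $W_H$-conjugacy classes of relevant subtori.
\item The stabilizer of $(S,Y_S)$ in $W$ is $W(S)$. It acts on $\delta_{(S,Y_S)}$ by $\sgn\cdot\eta_V\cdot\eta_\fh$. Here $\eta_V$ and $\eta_\fh$ are its characters on the half products of the $S$-modules $V$ and $\fh$.
\item If $S$ is relevant and no coroot of $L_S$ lies in $\ft_H$, there is exactly one branch of type $(S,Y_S)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Conjugacy.} For any $S\subset T$, the components of $(G/H)^S$ are $L_S$-orbits, as one sees on tangent spaces. Let $gH$ be a fixed point. Multiplying $g$ on the right by an element of $H$, we may assume $g^{-1}Sg\subset T_H$. Then $T$ and $gTg^{-1}$ are maximal tori of $L_S$. Multiplying $g$ on the left by an element of $L_S$, we may assume that $g$ normalizes $T$. So every $(S,Y)$ is $W$-conjugate to some $(S',Y_{S'})$ with $S'\subset T_H$.

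Let $S,S'\subset T_H$ and $wS=S'$. Then $wY_S=Y_{S'}$ if and only if $\dot w\in L_{S'}H$. This says that $w:S\to S'$ is induced by an element of $H$. By conjugacy of maximal tori in $Z_H(S')$, it is then induced by an element of $W_H$. This identifies the stabilizer in (2). Together with Lemma~\ref{l:branch}(2), it reduces (1) to its first sentence.

\emph{Existence.} Write $Y=Y_S$ and $L=L_S$. If a branch of type $(S,Y)$ exists, then $S$ is relevant because $c=0$. Suppose that none exists, and apply Theorem~\ref{A} to the $L$-variety $Y$. Each $\Lambda_\xi(Y)$ has dimension at most $\frac12\dim Y$, and is empty unless $\xi$ lies in one of finitely many proper subspaces of $\fs^\perp$. The union of the $\Lambda_\xi(Y)$ is stable under $B\cap L$ and meets every $L$-orbit. Hence $\dim Y<N_S+d_S+\frac12\dim Y$, and $S$ is not relevant.

\emph{The character.} The tangent space at the base point is $\fg/\fh\oplus V$. The half product of the $S$-module $\fg$ is the restriction of $\prod_{\alpha\in\Phi^+\smallsetminus\Phi_S}\alpha$. Its product with $\prod_{\alpha\in\Phi_S^+}\alpha$ therefore transforms by $\sgn$. This completes (2).

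\emph{Uniqueness.} Let $\alpha\in\Phi_S$. The cocharacter $\alpha^\vee$ fixes no point of $Y$. Indeed, otherwise it would be conjugate into $\ft_H$ by $L$, and hence by the Weyl group of $L$, contrary to the hypothesis.

Choose $\xi\perp\fs+\C\alpha^\vee$ so general that every rational vector orthogonal to $\xi$ lies in $\fs+\C\alpha^\vee$. The roots of $L_\xi$ are $\pm\alpha$. We claim that $Y\cap\mu^{-1}(\xi)$ is empty.

If not, this affine variety contains a closed $L_\xi$-orbit $O$. Its stabilizers are reductive, and one of them has a maximal torus $S'$ with $S\subset S'\subset T$. By \eqref{eq:perp} we have $\fs'\subset\fs+\C\alpha^\vee$. Since $\alpha^\vee\notin\fs'$, it follows that $S'=S$. As $S$ is central in $L$, it is the identity component of the stabilizer. Thus $\dim O=d_S+2$, and $\tL_\xi(Y)$ contains $O\times\mathbb P^1$, of dimension $d_S+3$. But Theorem~\ref{A} and \eqref{eq:dim} give
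\[
\dim\tL_\xi(Y)=\tfrac12\dim Y-N_S+2=d_S+2 .
\]
This contradiction proves the claim.

So $\tL_\xi(Y)$ lies over the regular nilpotent orbit of $\fl_\xi$. On that orbit $s_\alpha$ acts on the Springer sheaf by a scalar. It therefore acts by a scalar on $\Vg(Y,\xi)$. By Theorem~\ref{A}, it fixes every branch of type $(S,Y)$. The reflections $s_\alpha$ generate a group that is transitive on these branches, so there is only one.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:dual}

\subsection{The data}

In each row, $M=G\times^HV$ is a Whittaker induction attached to a nilpotent element $e$. Both $M$ and $M^\vee$ satisfy the hypotheses of Theorem~\ref{B}; see \cite{FGT,MWZ}. In rows 1--5 we have $G=G_1\times H$, the group $H$ is embedded diagonally, and $V=\fg_1^e$, with one exception noted below. In every row $V=\fh\oplus R$, where $R$ is as follows.

\emph{Rows 1--3.} Here $H$ is the smaller factor. The standard representation of $G_1$ is $\mathrm{std}_H\oplus\C^d$, and $e$ is regular on $\C^d$. If $d=0$, one adds $T^*\mathrm{std}_H$ to $V$ in row 1, and $\mathrm{std}_H$ in row 3. Thus
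\[
R=\mathrm{std}_H\oplus\mathrm{std}_H^*\oplus\C^d\ \text{ in row 1},\qquad
R=\mathrm{std}_H\oplus\C^{\lfloor d/2\rfloor}\ \text{ in rows 2 and 3}.
\]

\emph{Row 4.} Here $H=PGL_2$ and $\mathfrak{sp}_6=(\fh\otimes S^2\C^3)\oplus\mathfrak{so}_3$, with $e$ regular in $\mathfrak{so}_3$. So $R=\fh\oplus\C$.

\emph{Row 5.} Here $H$ is a long root $SL_2$ and $\fg_2=\fh\oplus\mathfrak{sl}_2\oplus(\C^2\otimes S^3\C^2)$, with $e$ in the short root $\mathfrak{sl}_2$. So $R=\C^2\oplus\C$.

\emph{Rows 6--9.} Here $H=PGL_2$, $V=\fg^e/\fh$ and $\fg=(\fh\otimes J)\oplus\mathfrak k$, with $e$ regular in $\mathfrak k$. The four cases are
\[
(\mathfrak k,J)=(\mathfrak{sl}_3,\mathfrak{gl}_3),\quad(\mathfrak{so}_5,S^2\C^5),\quad(\mathfrak{sp}_6,\wedge^2\C^6),\quad(\mathfrak f_4,\C\oplus\C^{26}).
\]
The Jordan types of $e$ on $J$ are $(5,3,1)$, $(9,5,1)$, $(9,5,1)$ and $(17,9,1)$. Also $\mathfrak k$ has rank $r-3$. So $R=\fh\oplus\C^{r-3}$.

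\medskip
In every row $\dim R=r$. The nonzero weights of $R$ are $\pm\gamma_1,\dots,\pm\gamma_k$, each with multiplicity one, where the $\gamma_i$ form a basis of $\ft_H^*$. Let $\beta_1,\dots,\beta_k\in\ft_H$ be the dual basis.

Identify $\ft$ with $(\ft^\vee)^*$ compatibly with $W$. After rescaling this identification on each factor, the $\beta_i$ are weights of $M^\vee$. In rows 1--3 they are $\varepsilon_i+\varepsilon_i'$ for $i\le k=\min(m,n)$, in the standard coordinates of the two factors. (In row 1 this uses a rescaling by $-1$ on one factor.) In rows 4--9 we have $k=1$, and $\beta_1$ is conjugate to the highest weight.

No coroot of $G$ lies in $\ft_H$. In rows 1--5 this holds because $\ft_H$ injects into both factors. In rows 6--9 the minuscule coweight $\beta_1$ is not proportional to a coroot.

For $0\le j\le k$ put $I_j=\{\pm\beta_1,\dots,\pm\beta_j\}$. Let $W_j$ be its stabilizer in $W$, and let $\tau_j$ be the character by which $W_j$ acts on the product $\beta_1\cdots\beta_j$. Define
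\begin{equation}\label{eq:A}
A=\bigoplus_{j=0}^k\operatorname{Ind}_{W_j}^W\tau_j .
\end{equation}

\subsection{The module $\Vg(M)$}

Condition \eqref{eq:rel} reads $\dim R^S=\dim R-2\dim S$. It says that exactly $\dim S$ of the $\gamma_i$ are nonzero on $\fs$. Equivalently, $\fs$ is spanned by some of the $\beta_i$. Up to $W_H$, the relevant tori are therefore $S_0,\dots,S_k$, where $\fs_j=\langle\beta_1,\dots,\beta_j\rangle$.

We claim that $W(S_j)=W_j$. The group $W_H$ permutes the $\pm\beta_i$, so $W(S_j)\subset W_j$. Conversely, an element $w\in W_j$ induces a signed permutation of $\beta_1,\dots,\beta_j$, and we must realize it in $W_H$.
\begin{itemize}
\item In row 1 it involves no signs, and $W_H$ is the symmetric group.
\item If $H=SO_{2m}$ and $j<m$, every signed permutation is realized. If $j=m$, the number of sign changes is even, because this holds for the component of $w$ in the Weyl group of $SO_{2m}$.
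\item In all other cases $W_H$ is the full group of signed permutations.
\end{itemize}
This proves the claim.

The character $\eta_V\eta_\fh$ is the character of $\gamma_1\cdots\gamma_j$ on $\fs_j$, which is $\tau_j$. Theorem~\ref{B} and Proposition~\ref{p:weights} now give $\Vg(M)\cong\sgn\otimes A$.

\subsection{The module $\Vg(M^\vee)$}

Apply Proposition~\ref{p:weights} to the group $G^\vee$, with $H=G^\vee$ and $V=M^\vee$. We show that the relevant tori are exactly the tori $S_I=(\bigcap_{\beta\in I}\ker\beta)^\circ$, for $I$ conjugate to some $I_j$. We also show that the centralizer of $S_I$ is $T^\vee$, and that $I$ is the set of weights of $M^\vee$ trivial on $S_I$.

\emph{Rows 1--3.} Let $S\subset T^\vee$. Consider the characters $\lambda$ of $S$ that occur in the two standard representations, with multiplicities $a_\lambda$ and $b_\lambda$. In row 1 let $\lambda$ run over all of them. In rows 2 and 3 let it run over the nonzero ones up to sign, and let the zero character have multiplicities $2a$ (or $2a+1$) and $2b$.

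If $\lambda$ takes $l$ values, then $\dim S\le l$. Counting dimensions, the left side of \eqref{eq:rel} minus the right side equals
\[
\sum_\lambda\bigl(2-(a_\lambda-b_\lambda)^2-a_\lambda-b_\lambda\bigr)-2(l-\dim S)-z .
\]
Here $z$ is $0$, $2(a-b)^2+2b$ and $2(a-b)^2+2a$ in rows 1, 2 and 3 respectively.

Every term is nonpositive. So $S$ is relevant exactly when all $a_\lambda,b_\lambda\le1$, $\dim S=l$, and in rows 2 and 3 also $a=b=0$. This says that $S$ is cut out by weights $\varepsilon_i\pm\varepsilon'_{i'}$ of $M^\vee$ with distinct indices $i$ and distinct indices $i'$. These weights and their negatives form a conjugate of some $I_j$. No root and no other weight is trivial on such a torus.

\emph{Rows 4--9.} The group $G^\vee\times\mathbb G_m$ has an open orbit on $M^\vee$ \cite{SK}, so $\dim M^\vee\git G^\vee\le1$. A branch with torus $S$ dominates $\fs^\perp$, so $d_S\le1$.

The torus $T^\vee$ is relevant, since $0$ is not a weight. If $d_S=1$, relevance means $\dim(M^\vee)^S=2+2N_S$. All weights have multiplicity one, and proportional weights are equal or opposite. So $S$ is relevant exactly when $S=(\ker\beta)^\circ$ for a weight $\beta$ that is not proportional to a root. These weights form the orbit $W\beta_1$.

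\medskip
In all rows, therefore, each $S_I$ carries exactly one branch, and its stabilizer is the stabilizer of $I$. Its polynomial $\delta$ is the restriction of the half product of the weights outside $I$. For $I=I_j$ this transforms under $W_j$ by $\rho\tau_j$. Hence $\Vg(M^\vee)\cong\rho\otimes A$.

\subsection{The character $\rho$}

If a reflection preserves a nonzero polynomial up to sign, that sign is $(-1)^v$, where $v$ is the order of vanishing along the reflecting hyperplane. So $\rho(s_\alpha)=(-1)^v$, where $v$ is the number of opposite pairs of weights of $M^\vee$ proportional to $\alpha$. Outside rows 3 and 5 there are no such weights, and $\rho=1$.

In rows 3 and 5, let $s$ be the reflection in a long root of the second factor of $G^\vee$. There is exactly one such pair of weights, so $\rho(s)=-1$. Any conjugate of an $I_j$ that is stable under $s$ is fixed by $s$ pointwise. So $\tr(s,A)$ is the number of these stable sets. It is positive, since it counts $I_0=\emptyset$. Hence $\rho\otimes A\not\cong A$. This completes the proof of Theorem~\ref{C}. \qed

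\medskip
In rows 4--9 the dimensions of $A$ are $9,7,11,17,17,29$. The first two agree with the counts in \cite{FGT,Ko}.

\end{document}
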